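\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\y}{\langle y\rangle}
\newcommand{\z}{\langle z\rangle}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sA}{\mathsf A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fg}{\mathfrak g}
\newcommand{\nn}[1]{[\![#1]\!]}
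\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Steady MHD past a semi-infinite plate]{Global-in-$x$ validity of Prandtl layer theory for steady magnetohydrodynamics past a semi-infinite plate at rest}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study 2D steady incompressible magnetohydrodynamic (MHD) flow past a semi-infinite, perfectly conducting, no-slip plate in a super-Alfv\'enic stream with aligned field. We prove that the Greenspan--Carrier similarity layer describes an exact solution in the whole flow domain, upstream and downstream to infinity, outside a disc of radius $O(\eps)$ about the leading edge. Here $\eps$ is the order of the viscosity and the resistivity. The error decays as a power of the local Reynolds number. The result extends to nonshear wedge flows and to all global boundary layers close to a similarity layer. Neither the velocity mismatch nor the magnetic field is assumed small.
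\end{abstract}
\maketitle

\section{Introduction}
\subsection{Formulation of the problem}
We consider the steady flow of a conducting fluid past the plate $\{Y=0,\ X\ge0\}$, which is at rest and perfectly conducting:
\begin{equation}\label{mhd}
\begin{cases}
\mathbf u\cdot\nabla\mathbf u-\mathbf h\cdot\nabla\mathbf h+\nabla P=\nu\eps\Delta\mathbf u,\\
\mathbf u\cdot\nabla\mathbf h-\mathbf h\cdot\nabla\mathbf u=\kappa\eps\Delta\mathbf h,\qquad \dv\mathbf u=\dv\mathbf h=0,\\
(\mathbf u,\p_Yh_1,h_2)=0\quad\text{on the plate}.
\end{cases}
\end{equation}
The constants $\nu,\kappa>0$ are fixed. Far from the plate the flow should approach $\mathbf u=(1,0)$, $\mathbf h=(b,0)$, where $0<b<1$. This is the problem of Greenspan and Carrier \cite{GC}.

We look for symmetric flows, so it is enough to work in the upper half-plane. At no extra cost we treat the sector $0<\arg Z<(1+\gamma)\pi/2$, where $Z=X+iY$ and $\gamma>0$. The side $\arg Z=0$ is the wall, and the other side is a line of symmetry. The outer velocity has stream function $\operatorname{Im}Z^{2/(1+\gamma)}$, and the outer field is $b$ times the outer velocity. The plate is the case $\gamma=1$. For $\gamma<1$ we have flow past a wedge, and for $\gamma>1$ a decelerating outer flow.

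Set
\[
\zeta=\xi+i\eta=re^{i\theta}=\sqrt{2/\eps}\,Z^{1/(1+\gamma)},\qquad t=\log r,\qquad 0\le\theta\le\pi/2,
\]
and write $\mathbf u=\eps(\phi_Y,-\phi_X)$, $\mathbf h=\eps(\psi_Y,-\psi_X)$. From now on $\nabla=(\p_t,\p_\theta)$, $\Delta=\p_t^2+\p_\theta^2$ and $\{f,g\}=f_\theta g_t-f_tg_\theta$. The system becomes
\begin{equation}\label{sys}
\{\phi,\omega\}-\{\psi,j\}=\nu\Delta\omega,\qquad \{\phi,\psi\}=\kappa\Delta\psi,\qquad (\omega,j)=r^{-2-2\gamma}\Delta(\phi,\psi),
\end{equation}
\begin{equation}\label{bc}
\phi=\phi_\theta=\psi=0\ \text{ on }\theta=0,\qquad \phi=\psi=\Delta\phi=0\ \text{ on }\theta=\pi/2 .
\end{equation}
Conversely, a solution of \eqref{sys}--\eqref{bc} gives a solution of \eqref{mhd}. The condition $\p_Yh_1=0$ is the second equation of \eqref{sys} evaluated on the wall. The outer flow is $(\phi,\psi)=(1,b)\xi\eta$. The parameter $\eps$ has disappeared: both the inviscid limit and the limit $|Z|\to\infty$ are the limit $r\to\infty$.

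The boundary layer variable is $y=r\theta$. Substitute $(\phi,\psi)=r(\sF,\sG)(t,y)$ and put
\[
U=\sF_y,\qquad H=\sG_y,\qquad \bar F=\sF+\sF_t,\qquad \bar G=\sG+\sG_t .
\]
At leading order we obtain the MHD Prandtl system in similarity variables,
\begin{equation}\label{prandtl}
\begin{cases}
U(\p_t+1-\gamma)U-\bar FU_y-H(\p_t+1-\gamma)H+\bar GH_y-\nu U_{yy}=(1-\gamma)(1-b^2),\\
U\bar G-\bar FH=\kappa H_y,\qquad \sF=\sF_y=\sG=0\ \text{ at }y=0 .
\end{cases}
\end{equation}

\begin{definition}\label{def}
A \emph{global layer} is a smooth solution of \eqref{prandtl} on $\{t\ge0,\ y\ge0\}$ with the following property. For some function $\mathsf d(t)$, bounded with all its derivatives, the functions $\sF-(y-\mathsf d)$ and $\sG-b(y-\mathsf d)$ and all their derivatives decay faster than any power of $y$, uniformly in $t$.

A \emph{profile} $(F,G)(y)$ is a global layer independent of $t$, and we write $d$ for its constant $\mathsf d$. It solves
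\begin{equation}\label{ode}
\nu F'''+FF''-GG''+(1-\gamma)(1-b^2-F'^2+G'^2)=0,\qquad \kappa G''=F'G-FG'.
\end{equation}
It is \emph{admissible} if $G'>0$ and $F'+G'>0$ on $[0,\infty)$. The distance from a global layer to the profile is
\[
\dist_k=\sup_{t,y}\sum_{i+l\le k}\y^k\big|\p_t^i\p_y^l(\sF_y-F',\sG_y-G')\big| .
\]
\end{definition}

The function $F'-G'$ is negative at the wall and positive at infinity. So an admissible profile always crosses the Alfv\'en speed, and \eqref{prandtl} is a forward--backward parabolic system near it. Since $F'-G'$ is analytic, it has finitely many zeros, each of finite order.

\subsection{Review of known works}
For the steady Navier--Stokes equations, the Prandtl expansion was justified over a short moving plate by Guo and Nguyen \cite{GN}. The no-slip wall was treated by Guo and Iyer \cite{GI} and by Gao and Zhang \cite{GZ}, and forced shear layers by G\'erard-Varet and Maekawa \cite{GM}. Iyer and Masmoudi \cite{IM} then proved validity globally in $x$, in a quadrant, for layers near the Blasius profile.

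Oleinik and Samokhin \cite{OS} list the corresponding MHD questions as open problems. In the unsteady case, Liu, Xie and Yang \cite{LXY1,LXY2} showed that a nonvanishing tangential field removes the loss of derivatives. In the steady case, Ding, Lin and Xie \cite{DLX} justified the expansion over a short moving plate. Ding, Ji and Lin \cite{DJL}, whose paper is our starting point, extended this to nonshear outer flows, with a field much weaker than the velocity. See also \cite{BS}. The global-in-$x$ result \cite{DJL2} again needs a moving plate, together with smallness assumptions on the data. For the no-slip wall, Liu, Yang and Zhang \cite{LYZ} proved the stability of forced, periodic, sub-Alfv\'enic shear layers. Gao, Lin and Zhao \cite{GLZ} recently constructed non-Alfv\'enic flows in a disk. In these steady works the layer stays on one side of the Alfv\'en speed.

The profiles \eqref{ode} with $\gamma=1$ were studied in \cite{GC,Gl,SW}. There are none for $b>1$ \cite{RS}. We know of no earlier theorem that relates them to solutions of \eqref{mhd} on the unbounded plate. For forward--backward problems in the classical Prandtl equation, see \cite{DMR,IM2}.

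\subsection{Main result}
\begin{theorem}\label{th1}
Let $\nu,\kappa,\gamma>0$ and $0<b<1$, and let $(F,G)$ be an admissible profile. For every $\sigma>0$ there are $R,C>0$ and a smooth solution of \eqref{sys}--\eqref{bc} in $\{r>R\}$ such that
\begin{equation}\label{est1}
\sum_{i\le2}\big|\nabla_{\xi,\eta}^{\,i}\big(\phi-\xi F(\eta),\ \psi-\xi G(\eta)\big)\big|\le Cr^{-1+\sigma}.
\end{equation}
\end{theorem}

The conclusion does not depend on exact self-similarity.

\begin{theorem}\label{th2}
For an admissible profile and $\sigma>0$, there are $k$ and $\rho>0$ with the following property. For every global layer with $\dist_k\le\rho$ there are $R_0,C$ such that, for each $R\ge R_0$, problem \eqref{sys}--\eqref{bc} has a smooth solution in $\{r>3R\}$ with
\begin{equation}\label{est2}
\begin{split}
\big|r^{-2}\p_\theta(\phi,\psi)-(1,b)\cos2\theta-(\sF_y-1,\sG_y-b)\big|&\le Cr^{-1+\sigma},\\
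\big|r^{-2}\p_t(\phi,\psi)-(1,b)\sin2\theta\big|&\le Cr^{-1+\sigma}.
\end{split}
\end{equation}
Here the layer is evaluated at $(\log(r/R),r\theta)$.
\end{theorem}

With $R=\sqrt{2/\eps}$, Theorem \ref{th2} is an inviscid limit towards one fixed layer on the fixed unbounded region $|Z|>3^{1+\gamma}$. For the plate, the error in $(\mathbf u,\mathbf h)$ is at most $C(\eps/|Z|)^{(1-\sigma)/2}$. Theorem \ref{th1} and Appendix \ref{apA} give the following unconditional statement.

\begin{corollary}\label{cor}
There is $b_*=b_*(\nu,\kappa)\in(0,1]$, with $b_*=1$ when $\nu=\kappa$, such that the following holds. Let $0<b<b_*$ and $\sigma>0$. There are a profile $(F,G)$ and constants $C_*,C$ such that, for every $\eps>0$, problem \eqref{mhd} has a smooth solution in the whole plane outside the plate and the disc $|Z|\le C_*\eps$. With $\eta=|\operatorname{Im}\sqrt{2Z/\eps}|$, it satisfies
\[
|\mathbf u-(F'(\eta),0)|+|\mathbf h-(G'(\eta),0)|\le C\Big(\frac{\eps}{|Z|}\Big)^{1/2},
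\]
and the wall shear is
\[
\p_Yu_1(X,0^+)=\frac{F''(0)}{\sqrt{2\eps X}}\Big(1+O\big((\eps/X)^{1-\sigma}\big)\Big).
\]
\end{corollary}

\begin{remark}
The solutions are unforced, and the only artificial boundary is the arc around the leading edge. We assume nothing about the sign of the pressure gradient, the wall shear or the spectrum of the profile. Reversed flow is allowed while $F'>-G'$.
\end{remark}

\begin{remark}
We do not solve the problem inside the disc $|Z|\le C_*\eps$, where the local Reynolds number is bounded. We do not prescribe data on the arc, and we do not claim uniqueness. Theorem \ref{th2} takes the layer as given; the only layers constructed here are the plate profiles of Appendix \ref{apA}.
\end{remark}

\subsection{Main ideas and sketch of the proof}
We build an approximate solution whose residual is $O(r^{-n})$ with $n$ large. The linearized operator then has to be inverted on functions that decay like $r^{-N}$, for a large $N$. There are four points.

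(i) The weight $r^N$ has the wrong sign for downstream transport. However, the outer flow is potential, so vorticity and current stay near the wall. On them we use the weight $r^N\y^M$ with $M\ge4N$, which decreases along the outer streamlines. The potential part of the perturbation carries only the weight $r^N$.

(ii) With this weight the linear problem need not have index zero on a half-line in $t$. We close the $t$-line into a long circle, on which the layer thickness slowly returns to its initial value. On the circle the index is zero. The closure is chosen so that the limiting layer operator is everywhere the linearization at the profile. That operator is invertible for all but finitely many $N$ in a given range.

(iii) The energy of Alfv\'en waves has no sign in the layer. We combine the conserved momentum of these waves with a second multiplier, whose coefficient is proportional to $(U+H)^{-1}$. The resulting dissipation is positive across the Alfv\'en speed.

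(iv) The momentum multiplier violates the no-slip condition and produces a wall term. A similar term is avoided in \cite{LYZ} by a degenerate weight. We bound it by a Rellich identity.

The unknowns $f$ and $\chi$ used below are adapted from \cite{LXY1,LXY2,LYZ}. Parabolic coordinates for the plate are classical \cite{Ka}, and the treatment of weights by an operator pencil follows Kondratiev \cite{Ko}.

\smallskip
\noindent\textbf{Notation.} We write $\y=(1+y^2)^{1/2}$. A smooth function $g(t,y)$ has \emph{order $\alpha$} if $|\p_t^i\p_y^lg|\le C_{iln}e^{\alpha t}\y^{-n}$ for all $i,l,n$. We fix a cutoff $\Theta(\theta)$ that equals $1$ near $0$ and is supported in $\theta\le\pi/16$.

\section{The approximate solutions}
\subsection{The linearized boundary layer system}
Linearizing the layer equations at $e^t(\sF,\sG)$ gives the operators
\begin{align*}
\cP_1={}&U(\p_t+1-2\gamma)\phi_y+U_t\phi_y-\bar F\phi_{yy}-U_y\phi_t-\nu\phi_{yyy}\\
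&-H(\p_t+1-2\gamma)\psi_y-H_t\psi_y+\bar G\psi_{yy}+H_y\psi_t,\\
\cP_2={}&U\psi_t-\bar F\psi_y+\bar G\phi_y-H\phi_t-\kappa\psi_{yy}.
\end{align*}
Put
\[
f=\psi/H,\qquad \chi=\phi-Uf,\qquad v=(\chi_y+Uf_y,\ Hf_y).
\]
After this substitution the terms containing $f_t$ cancel. The coefficients of $f$ are the $y$-derivatives of the equations \eqref{prandtl}, so they vanish. Since $\chi_y=v_1-Uv_2/H$, we find
\begin{equation}\label{P2}
\cP_2=-H\chi_t+\bar G\chi_y-\kappa\p_yv_2,
\end{equation}
\begin{equation}\label{L}
\Big(\cP_1-\frac{U_y}H\cP_2,\ H\p_y\frac{\cP_2}{H}\Big)=Lv:=\sA(\p_t-y\p_y)v-\mathsf Dv_{yy}+B_1v_y+B_0v .
\end{equation}
Here
\[
\sA=\begin{pmatrix}U&-H\\-H&U\end{pmatrix},\qquad \mathsf D=\operatorname{diag}(\nu,\kappa),
\]
and the matrices $B_0,B_1$ are bounded with all derivatives. The wall conditions $\phi=\phi_y=\psi=0$ give $v_1=0$ and $\kappa\p_yv_2=-\cP_2$ at $y=0$.

The right sides of \eqref{P2} and \eqref{L} also make sense when $(\sF,\sG)$ does not solve \eqref{prandtl}. In that case we take them as the definitions of $\cP_1$ and $\cP_2$. Let
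\[
V_M=\{v:\ \y^Mv\in H^1(\R_+),\ v_1(0)=0\}.
\]

\begin{proposition}\label{prop-layer}
There is $C_0$ such that for each integer $M>C_0$ there is a finite set $\Sigma_M\subset\R$ with the following properties. Let $\alpha\notin\Sigma_M$ be real, with $|\alpha|\le M-C_0$.

\textup{(i)} Let $L$ be taken at the profile. Suppose that $Lv=0$ on $\R\times\R_+$, that $\p_yv_2=0$ at $y=0$, and that $\sup_\tau e^{-\alpha\tau}\|v\|_{L^2(\tau,\tau+1;V_M)}<\infty$. Then $v=0$.

\textup{(ii)} There are $k$ and $\rho>0$ with the following property. Let $(\sF,\sG)$ be defined for all $t\in\R$, with the wall conditions and the decay of Definition \ref{def}, and with $\dist_k\le\rho$. Let $g_1,g_2$ vanish for $t\le0$ and have some order less than $\alpha$. Then the problem
\[
Lv=\Big(g_1-\frac{U_y}{H}g_2,\ H\p_y\frac{g_2}H\Big),\qquad v_1=\kappa\p_yv_2+g_2=0\ \text{ at }y=0,
\]
has a solution of order $\alpha$. Each bound on $v$ depends on finitely many bounds on the data and the coefficients.
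\end{proposition}

The proof is in Appendix \ref{apB}. In case (ii), we recover $f$ and $\chi$ by integrating from $y=0$. This gives $(\phi,\psi)$ satisfying the wall conditions and $\cP_i=g_i$. The pair tends rapidly to limits $(\phi^\infty,\psi^\infty)(t)$ as $y\to\infty$.

Letting $y\to\infty$ in \eqref{P2} shows that $\chi(t,\infty)$ is constant on $\R$. It is also $O(e^{\alpha t})$. Hence
\begin{equation}\label{match}
\psi^\infty=b\phi^\infty\qquad\text{if }\alpha\ne0 .
\end{equation}

\subsection{The ideal MHD correctors}
If $h$ is harmonic, then $(h,bh)$ solves \eqref{sys} exactly. So the outer correctors only require the Laplace equation in the strip $\R\times(0,\pi/2)$.

\begin{lemma}\label{harm}
Let $\alpha\notin2\mathbb Z$.

\textup{(i)} Suppose that all derivatives of $g(t)$ are $O(e^{\alpha t})$. Then there is a harmonic $h$ with $h(t,0)=g$ and $h(t,\pi/2)=0$, all of whose derivatives are $O(e^{\alpha t})$.

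\textup{(ii)} If $\phi$ vanishes on both sides of the strip and $e^{-\alpha t}\phi\in H^2_{\rm loc}$ is periodic in $t$, then
\[
\sup_{\theta,\tau}e^{-\alpha\tau}\|\phi(\cdot,\theta)\|_{L^2(\tau,\tau+1)}\le C\sup_\tau e^{-\alpha\tau}\int_0^{\pi/2}\theta\,\|\Delta\phi(\cdot,\theta)\|_{L^2(\tau,\tau+1)}\,d\theta .
\]
\end{lemma}

\begin{proof}
On the mode $e^{st}$, the Poisson and Green kernels are
\[
\frac{\sin s(\pi/2-\theta)}{\sin(s\pi/2)},\qquad
-\frac{\sin(s\theta_<)\,\sin s(\pi/2-\theta_>)}{s\sin(s\pi/2)},
\]
where $\theta_<$ and $\theta_>$ are the smaller and the larger of $\theta,\theta'$. They are holomorphic in a strip $|\operatorname{Re}s-\alpha|\le c$. There they are bounded by $C$ and by $C\theta'$, respectively.

Split the data into pieces supported in unit intervals of $t$, and apply Plancherel's theorem on both edges of this strip. Relative to $e^{\alpha t}$, the contribution of each piece decays like $e^{-c|t-\tau|}$ away from its support, so the contributions can be summed. In (ii) the sum equals $\phi$. Indeed, a harmonic function of size $O(e^{\alpha t})$ that vanishes on both sides is zero.
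\end{proof}

Let $(\phi^1,\psi^1)(t,y)$ tend rapidly to $(1,b)\phi^\infty(t)$, and let $h$ be the harmonic extension of $\phi^\infty$. We define the \emph{lift}
\[
\mathcal E(\phi^1,\psi^1)=\Big(h+\Theta\big[\phi^1-\phi^\infty-\theta h_\theta(t,0)e^{-y^2}\big],\ \ bh+\Theta\big[\psi^1-b\phi^\infty\big]\Big),\qquad y=r\theta .
\]
It has the same wall values of $\phi,\phi_\theta,\psi$ as $(\phi^1,\psi^1)$, and it satisfies \eqref{bc} on $\theta=\pi/2$. We say that the lift has order $\alpha$ if the bracketed terms have order $\alpha$ and all derivatives of $h$ are $O(e^{\alpha t})$.

\subsection{Construction of approximate solutions}
Fix $t_0=\log R\ge0$ and translate the given layer by $t_0$. Using a cutoff in $t$, we join it to $(F,G)$ on the interval $[t_0,t_0+\frac14]$. The result, still called $(\sF,\sG)$, is defined for all $t$ and solves \eqref{prandtl} for $t\ge t_0+\frac14$. Put
\[
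(\Phi^0,\Psi^0)=(1,b)\xi\eta+\mathcal E\big(e^t(\sF-y),\ e^t(\sG-by)\big).
\]
This pair satisfies \eqref{bc}. The normalized residuals are
\[
\cN_1=r^{2\gamma-2}\big(\{\phi,\omega\}-\{\psi,j\}-\nu\Delta\omega\big),\qquad \cN_2=r^{-2}\big(\{\phi,\psi\}-\kappa\Delta\psi\big).
\]

\begin{proposition}\label{prop-app}
Let $0<\sigma<\frac14$ and $n\ge1$. There are $k$ and $\rho>0$ such that, if $\dist_k\le\rho$, there is a pair $(\Phi,\Psi)$ satisfying \eqref{bc} with the following properties, uniformly in $t_0$.

\textup{(i)} $(\Phi,\Psi)-(\Phi^0,\Psi^0)$ is a finite sum of lifts of order at most $\sigma$. If the layer is the profile, their order is at most $-1+\sigma$.

\textup{(ii)} $\cN_1(\Phi,\Psi)$ and $\cN_2(\Phi,\Psi)$ vanish for $\theta\ge\pi/16$, and have order $-n$ on $t\ge t_0+\frac12$.
\end{proposition}

\begin{proof}
The harmonic parts solve \eqref{sys} exactly. So every term of the residual contains a factor that is supported in $\theta\le\pi/16$ and decays rapidly in $y$. We may therefore expand the harmonic factors at $\theta=0$ by Taylor's formula and disregard powers of $y$. Derivatives of $\Theta$ contribute terms of every order.

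In the variables $(t,y)$ we have
\[
\{f,g\}=r(f_yg_t-f_tg_y),\qquad \Delta=r^2\p_y^2+(\p_t+y\p_y)^2 .
\]
A lift of order $\alpha$ differs from the lifted pair by $O(r^{\alpha-1})$. Thus $(\Phi^0,\Psi^0)=r(\sF,\sG)+O(1)$, and by \eqref{prandtl} its residual has order $0$. For the profile we have $h=-d\xi$ and $h_\theta(t,0)=0$. The difference is then $O(r^{-1})$, and the residual has order $-1$.

Suppose that the residual has order $\alpha_1\le0$. Choose $\alpha\in(\alpha_1,\alpha_1+\sigma)$ outside $2\mathbb Z\cup\Sigma_M$, with $M$ large. Cut the residual off in $t$. By Proposition \ref{prop-layer}(ii), solve
\[
\cP_1=\int_y^\infty\cN_1\,dy',\qquad \cP_2=-\cN_2 .
\]
By \eqref{match} we can add the lift of the solution, which has order $\alpha$. This changes the residual by $(\p_y\cP_1,\cP_2)$, up to terms of order $\alpha-1+\sigma$. These terms include the products of two corrections. Hence the order of the residual drops by at least $\frac12$.

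Finitely many steps prove (ii). The cutoffs in $t$ can be nested inside $(t_0+\frac14,t_0+\frac12)$, and $\rho$ has to be small for only finitely many $\alpha$.
\end{proof}

\section{Proof of the main theorems}
\subsection{The remainder terms}
We embed the linearization of $(\cN_1,\cN_2)$ in a family of operators with periodic coefficients. Let $\delta(t)>0$ be smooth and periodic, with any period, and put $\lambda=-\delta'/\delta$. We require $-\frac1{32}\le\lambda\le1$ and fixed bounds on the derivatives of $\lambda$. Set
\[
y=\theta/\delta,\qquad p=e^t/\delta,\qquad m=e^{2\gamma t}\delta^{-2}.
\]
A \emph{background} is a smooth pair $\Phi=p(\Phi_e+\Phi_p)$, $\Psi=p(b\Phi_e+\Psi_p)$ satisfying $\Phi=\Phi_\theta=\Psi=0$ on the wall, where
\begin{equation}\label{bg}
\begin{gathered}
\Phi_e=\sin\theta\cos\theta+\delta\,(-d\cos\theta+e_0(t,\theta)),\\
\Phi_p=\delta\Theta\,(F-y+d+e_1(t,y)),\qquad \Psi_p=\delta\Theta\,(G-b(y-d)+e_2(t,y)).
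\end{gathered}
\end{equation}
The $e_i$ are periodic in $t$, and $e_0(t,\pi/2)=0$. The \emph{size} of the background is
\[
\sup\delta+\|e_0\|_{C^{k_0}}+\|\y^{k_0}(e_1,e_2)\|_{C^{k_0}}.
\]
With $(\Omega,J)=m^{-1}\Delta(p\Phi_p,p\Psi_p)$ and $(\omega,j)=m^{-1}\Delta(\phi,\psi)$, define
\begin{align*}
\cL_1&=\frac{\delta^2m}{p}\big(\{\Phi,\omega\}-\{\Psi,j\}+\{\phi,\Omega\}-\{\psi,J\}\big)-\nu\delta^4m\Delta\omega,\\
\cL_2&=p^{-1}\big(\{\Phi,\psi\}+\{\phi,\Psi\}\big)-\kappa\delta^2\Delta\psi .
\end{align*}
These operators have periodic coefficients. On an interval where $\delta=e^{-t}$ and $p\Phi_e$ is harmonic, they are the linearization of $(\cN_1,\cN_2)$ at $(\Phi,\Psi)$.

Fix a large number $N\notin2\mathbb Z$ and an integer $M\in[4N,8N]$ with $-N\notin\Sigma_{M-1}$. Put $k_0=M+20$. Let $\mathcal X$ be the space of $(\phi,\psi)\in H^4_{\rm loc}\times H^3_{\rm loc}$ such that $e^{Nt}(\phi,\psi)$ is periodic, \eqref{bc} holds, and $\Delta\psi=0$ on $\theta=\pi/2$. Define
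\[
\nn g=\sup_\tau e^{N\tau}\Big(\int_\tau^{\tau+1}\!\!\int_0^{\pi/2}|g|^2\,\delta^{-1}d\theta\,dt\Big)^{1/2}.
\]
For $(\phi,\psi)\in\mathcal X$ we write
\[
w=\delta^2\Delta(\phi,\psi),\qquad \fl=\sum_{i\le2}\delta^i|\nabla^i(\phi,\psi)|,\qquad
\mathfrak D=\nn{\y^M(|\cL_1|+|\cL_2|+\delta|\nabla\cL_2|)}.
\]

\begin{proposition}\label{prop-lin}
If $N$ is large, there are $\rho_1,C>0$ such that
\[
\nn{\y^Mw}\le C\,\mathfrak D\qquad\text{on }\mathcal X
\]
for every background of size at most $\rho_1$. The constants do not depend on the period or on $\inf\delta$.
\end{proposition}

\subsection{Linear stability estimates}
In this subsection
\[
U=\Phi_\theta,\qquad H=\Psi_\theta,\qquad \mathbf B=p^{-1}(\Psi_\theta,-\Psi_t).
\]
For small size, $H/p$ and $(U+H)/p$ are bounded below on $\theta\le\pi/8$. There we put $f=\psi/H$ and $n=U/H$. We have $n=1/b$ for $\theta\ge\pi/16$, and we extend $n$ by this value. Set
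\[
\chi=\phi-n\psi,\qquad E=\{\Phi,\Psi\},\qquad S=\{\Phi,\Omega\}-\{\Psi,J\},
\]
\[
\tilde\omega=\omega-f\Omega_\theta,\qquad \tilde j=j-fJ_\theta .
\]
For any functions $A,B$ we have $\{fA_\theta,B\}+\{A,fB_\theta\}=\p_\theta(f\{A,B\})$. This gives
\begin{align}
\{\Phi,\psi\}+\{\phi,\Psi\}&=-\{\Psi,\chi\}+\p_\theta(fE),\label{id2}\\
\{\Phi,\omega\}-\{\Psi,j\}+\{\phi,\Omega\}-\{\psi,J\}&=\{\Phi,\tilde\omega\}-\{\Psi,\tilde j\}+\{\chi,\Omega\}+\p_\theta(fS).\label{id1}
\end{align}
We also have $\{\Phi,\cdot\}=n\{\Psi,\cdot\}+(E/H)\p_\theta$.

Let $\ell$ denote any coefficient supported in $\theta\le\pi/16$ which is $O(\y^{-M-3})$, together with the few derivatives $\p_t$ and $\delta\p_\theta$ that we need. From \eqref{bg},
\begin{equation}\label{sizes}
n=\frac1b+\ell,\qquad E=p^2\delta\ell,\qquad \delta^2m(\Omega,J)=p\delta\ell,\qquad \delta^2mS=p^2\delta\ell .
\end{equation}

\begin{lemma}[Potential estimates]\label{lem-pot}
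\[
\nn{\y^{-3/4}(\phi,\psi)}+\nn{\y^{1/4}\delta\nabla(\phi,\psi)}+\nn{\delta^2\nabla^2(\phi,\psi)}\le C\nn{\y^Mw}.
\]
\end{lemma}

\begin{proof}
On a unit interval of $t$, the values of $\delta$ are comparable. So the right side in Lemma \ref{harm}(ii), with $\alpha=-N$, is at most $C\nn{\y^2w}$. Since $\y^{-3/2}$ is integrable, this bounds the first term.

Next multiply $\delta^2\Delta\phi=w_1$ by $\y^{1/2}\phi$ and by the square of a cutoff in $t$. Because $\delta\lesssim\y^{-1}$, the errors are bounded by the integrals of $\y^{-3/2}\phi^2$ and $\y^{1/2}|w_1\phi|$. This bounds the second term. The third follows from the $H^2$ estimate for the Dirichlet problem. The proof for $\psi$ is the same.
\end{proof}

\begin{lemma}[Weighted estimates]\label{lem-far}
If $N$ is large and the size is small, there is $R_1$ such that
\[
\nn{\y^M(w,\chi,\delta\nabla\chi,\delta^2\nabla^2\chi)}+\nn{1_{y\ge2R_1}\y^M\delta\nabla w}\le C\big(\nn{\y^{-2}\fl}+\mathfrak D\big).
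\]
\end{lemma}

\begin{proof}
Let $\fe$ denote any term bounded by a constant times
\[
\y^{-M-2}\fl+|\cL_1|+|\cL_2|+\delta|\nabla\cL_2| .
\]
Put $q=\delta^2m(n\tilde\omega-\tilde j)$ and $c=\delta^2\Delta\chi$. By \eqref{sizes},
\begin{equation}\label{qc}
q=nw_1-w_2+\ell\psi,\qquad c=w_1-nw_2+\ell\psi+\ell\,\delta\nabla\psi .
\end{equation}
We claim that
\begin{align}
\mathbf B\cdot\nabla\chi+\kappa w_2&=\fe,\label{f0}\\
\mathbf B\cdot\nabla q-\nu\delta^2\Delta w_1&=O(|w|+\delta^2|\nabla w_1|)+\fe+\delta\dv\fe,\label{f1}\\
\mathbf B\cdot\nabla c+\kappa\delta^2\Delta w_2&=O(\delta|\nabla\chi|+\delta^2|\nabla^2\chi|)+\fe+\delta\dv\fe,\label{f2}
\end{align}
where the constants in $O(\cdot)$ do not depend on $N$.

Equation \eqref{f0} is \eqref{id2}; its right side is $\ell\psi+\ell\delta\psi_\theta-\cL_2$. On the support of $\ell$, the first component of $\mathbf B$ is bounded below and the second is $O(\theta)$. So \eqref{f0} also shows that $\ell\chi_t=\fe$. This handles the term $\chi_t\Omega_\theta$ in \eqref{id1}, and \eqref{f1} follows from \eqref{sizes}.

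For \eqref{f2}, apply $\delta^2\Delta$ to \eqref{f0}. In the commutator, the outer part of $\mathbf B$ gives the $O(\cdot)$ term. The layer part of $\mathbf B$ is $(\ell,\delta\ell)$, and it gives $\delta\p_\theta(\ell\chi_t)+\ell\chi_t+\fe$.

Let $\vartheta$ vanish on $[0,1]$ and equal $1$ on $[2,\infty)$. For $\tau\in\R$, put
\[
\Lambda_0=\delta^{-1/2}e^{Nt-\langle t-\tau\rangle}y^M,\qquad \Lambda=\vartheta(y/R_1)\Lambda_0 .
\]
Write $s(\theta)=\sin2\theta/(2\theta)$. Up to $O(\delta)$ and layer terms,
\[
\mathbf B=b\big(\cos2\theta,\ -(1+\lambda)\sin\theta\cos\theta\big).
\]
Therefore, for $y\ge1$,
\[
-\mathbf B\cdot\nabla\log\Lambda_0=b\big[Ms-N\cos2\theta+M\lambda(s-\cos2\theta)\big]+O(1+M/y).
\]
On $[0,\pi/2]$ we have $s\ge0$, $\ 4s-\cos2\theta\ge1$ and $0\le s-\cos2\theta\le2$. So the bracket is at least $N-M/16\ge N/2$. Take $R_1\ge M$ so large that $n\ge(1+b^{-1})/2$ for $y\ge R_1$. In that region,
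\[
-\mathbf B\cdot\nabla\log\Lambda_0\ge bN/2-C,\qquad \delta|\nabla\Lambda_0|\le C\Lambda_0,
\]
with $C$ independent of $N$.

Test \eqref{f0}, \eqref{f1} and \eqref{f2} with $\Lambda^2\chi$, $\Lambda^2q/\nu$ and $\Lambda^2c/\kappa$ on the whole strip. There are no boundary terms, since $\chi=q=c=0$ on $\theta=\pi/2$. By \eqref{qc}, up to errors of type $\fe$ the dissipation is
\[
\delta^2(\nabla w_1\cdot\nabla q-\nabla w_2\cdot\nabla c)
=\delta^2\,\frac{n|\nabla q|^2-2\nabla q\cdot\nabla c+n|\nabla c|^2}{n^2-1}
\ge\frac{\delta^2|\nabla(q,c)|^2}{n+1}.
\]
The $H^2$ estimate for $\Lambda\chi$ bounds $\Lambda\delta\nabla\chi$ and $\Lambda\delta^2\nabla^2\chi$ in $L^2$ by $\Lambda c$ and $\Lambda\chi$. All terms containing derivatives of $\vartheta$ are supported in $y\le2R_1$, and are controlled by $\fl$ there. We obtain
\[
(bN/2-C)\|\Lambda(\chi,q,c)\|_{L^2}^2+C^{-1}\|\Lambda\delta\nabla(q,c)\|_{L^2}^2\le C_N\big(\nn{\y^{-2}\fl}+\mathfrak D\big)^2 .
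\]
Choose $N$ large, take the supremum over $\tau$, and use \eqref{qc}.
\end{proof}

\subsubsection*{The limiting problem}
Suppose that Proposition \ref{prop-lin} fails. Then there are backgrounds whose sizes tend to zero, and elements of $\mathcal X$ with
\[
\nn{\y^Mw}=1,\qquad \mathfrak D\to0 .
\]
We omit the index of the sequence. By Lemma \ref{lem-pot}, $\nn{\y^{-1}\fl}\le C$. Lemma \ref{lem-far} then gives $R_2$ and $c_0>0$ such that, after a translation in $t$ and multiplication by a constant,
\begin{equation}\label{lower}
\int_0^1\!\!\int_0^{R_2}\fl^2\,dy\,dt\ge c_0 .
\end{equation}

Use the variables $(t,y)$. In them, $(\phi,\psi)$ is locally bounded in $L^2_tH^2_y$, and we pass to a weak limit. The bracket is $\delta^{-1}$ times the bracket in $(t,y)$, and $\delta^2\Delta$ tends to $\p_y^2$. Moreover, $\delta^2m=e^{2\gamma t}$ and $e^{-t}(\Phi,\Psi)\to(F,G)$. So the limit solves $\p_y\cP_1=\cP_2=0$ at the profile, whatever the functions $\lambda$ are. It also satisfies the wall conditions.

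For the limit, $e^{Nt}(\phi_y,\psi_y)$ and $e^{Nt}\y^M(\phi_{yy},\psi_{yy})$ are bounded in $L^2$ on unit intervals of $t$. Hardy's inequality then bounds $e^{Nt}\y^{M-1}(\phi_y,\psi_y)$. In particular $\cP_1$ vanishes at $y=\infty$, so $\cP_1=0$. Proposition \ref{prop-layer}(i), with $\alpha=-N$ and weight $M-1$, gives $v=0$. Thus
\begin{equation}\label{weak}
(\phi,\psi)\rightharpoonup0\quad\text{locally in }L^2_tH^2_y .
\end{equation}
To contradict \eqref{lower}, it remains to show that this convergence is strong.

\subsubsection*{Flux coordinates}
Work on $|t|<6$ and put $\delta_*=\delta(0)$. Dividing by constants, which does not change $\cL_1$ or $\cL_2$, we may assume $p(0)=m(0)=1$. Take $t$ and $z=\Psi/\delta_*$ as coordinates, so that $z$ is comparable to $y$. Let
\[
\mathcal W_i=\{|t|<i,\ 0<\delta_*z<is_0\},
\]
where $s_0$ is so small that $\mathcal W_6\subset\{\theta<\pi/8\}$.

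For the rest of this subsection, $\p_t$ is taken at fixed $z$, the gradient is $\nabla=(\delta_*\p_t,\p_z)$, and $\dv$ is the corresponding divergence. Norms are those of $L^2(dt\,dz)$. Set
\[
\fg=\frac1H\begin{pmatrix}1&-G_*\\-G_*&G_*^2+H^2\end{pmatrix},\qquad \cA=\dv(\fg\nabla\,\cdot\,),\qquad a=U^2-H^2,\qquad W=(\chi,f).
\]
Here $G_*$ is minus the $t$-derivative of $\Psi$ at fixed $\theta$. Then $\delta_*^2\Delta=H\cA$. The coefficients $U,H,\fg$ satisfy $|\p_t^i\p_z^l(\cdot)|\le C\z^{-l}$ for the orders that we use. On the wall, $U=f=\chi=\chi_z=0$. By Lemma \ref{lem-pot},
\begin{equation}\label{bounds}
\|\nabla^2W\|+\|\z^{1/4}\nabla W\|+\|\z^{-3/4}W\|\le C\qquad\text{on }\mathcal W_6 .
\end{equation}

In the new coordinates, $\{\Psi,\cdot\}=H\p_t$. Hence
\begin{align*}
\{\Phi,\tilde\omega\}-\{\Psi,\tilde j\}&=H\p_t\frac{U\tilde\omega-H\tilde j}{H}+\p_\theta\frac{E\tilde\omega}{H},\\
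\{\chi,\Omega\}&=-H\p_t\frac{\chi\Omega_\theta}H+\p_\theta(\chi\,\p_t\Omega).
\end{align*}
A direct computation gives
\[
\delta_*^2m\,(U\tilde\omega-H\tilde j-\chi\Omega_\theta)=HQ+O(\delta_*^2)W,
\]
where
\[
Q=\dv\mathbf q,\qquad \mathbf q=\fg\,(a\nabla f+U\nabla\chi-\chi\nabla U).
\]
The term $O(\delta_*^2)W$ comes from $\Delta\p_\theta(p\Phi_e)$.

Let $\mu(t)=p\delta^2/\delta_*^2$, which is bounded above and below. By \eqref{id2}--\eqref{sizes}, the linearized system becomes
\begin{align}
\p_tQ-\nu\cA\omega_*&=\dv\mathbf r+r_0,\qquad \omega_*=\mu H\cA(\chi+Uf),\label{n1}\\
\chi_t+\kappa\mu H\cA f&=e .\label{n2}
\end{align}
The remainders satisfy
\begin{equation}\label{rem}
\|\mathbf r\|+\|\z r_0\|+\|\nabla e\|_{\{z<1\}}\le C,\qquad \|e\|\le C\big(\|\nabla W\|+\|W/\z\|\big)+o(1).
\end{equation}
They collect the data, the terms containing $E$, $S$ or $\p_t\Omega$, the term $O(\delta_*^2)W$, and the terms in which a derivative falls on $m$ or $\mu$. In \eqref{n2} they also include the derivatives of $H$ in $\cA(Hf)$.

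Below, $\varpi\ge0$ denotes a smooth cutoff that is a function of $(t,\delta_*z)$, unless stated otherwise.

\begin{lemma}[First derivatives]\label{lem-first}
We have $\|\nabla W\|+\|W/\z\|\to0$ on $\mathcal W_4$.
\end{lemma}

\begin{proof}
For small $\tau>0$, put
\[
A_\tau u=\frac1\tau\int_0^\tau u(t+t')\,dt',\qquad P_\tau=1-A_\tau,\qquad B_\tau u=\int_0^\tau\Big(1-\frac{t'}\tau\Big)u(t+t')\,dt' .
\]
Then $B_\tau\p_t=-P_\tau$ and $\|B_\tau\|\le\tau$. The commutator of $P_\tau$ with a coefficient is $O(\tau)$.

By \eqref{n2}, $\|\chi_t\|\le C$, so $\|P_\tau\chi\|\le C\tau$. Interpolation with \eqref{bounds} gives $\|\nabla P_\tau\chi\|\le C\tau^{1/2}$ on $\mathcal W_5$. Consequently
\[
P_\tau\mathbf q=a\fg\nabla P_\tau f+O(\tau^{1/2})\quad\text{in }L^2(\mathcal W_5).
\]

For small $\iota>0$, let $\mathcal Z_\iota=\{|a|\le\iota\}\cup\{z\le2\iota\}$. This set lies in a bounded range of $z$. On bounded sets, $a-p^2(F'^2-G'^2)(y)$ tends to zero uniformly. So, far enough along the sequence, the vertical sections of $\mathcal Z_\iota$ have measure at most some $m_\iota$, with $m_\iota\to0$ as $\iota\to0$. By \eqref{bounds}, $W$ and $\nabla W$ are bounded in $L^2_tL^\infty_z$ on bounded sets. Therefore
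\begin{equation}\label{thin}
\int_{\mathcal Z_\iota}\big(|P_\tau f|^2+|\nabla P_\tau f|^2\big)\le Cm_\iota .
\end{equation}

Let $\vartheta_\iota=\vartheta(z/\iota)\,\mathrm s(a/\iota)$. Here $\vartheta$ is as above, and $\mathrm s$ is smooth, odd, nondecreasing and equal to $1$ on $[1,\infty)$. Take $\varpi$ supported in $\mathcal W_5$ and equal to $1$ on $\mathcal W_4$. Test \eqref{n1} with $B_\tau^*(\varpi\vartheta_\iota P_\tau f)$, which vanishes near the wall. The viscous term and the right side are $O_\iota(\tau)$. So
\[
\Big|\int a\fg\nabla P_\tau f\cdot\nabla(\varpi\vartheta_\iota P_\tau f)\Big|\le C_\iota\tau^{1/2}.
\]

The term with $\nabla\varpi$ is $O(\tau)$, because $\|\delta_*P_\tau f\|\le\tau\|\nabla f\|$. The term with $\nabla\vartheta_\iota$ is $O(m_\iota)$. Indeed, $|a\nabla\mathrm s(a/\iota)|\le C1_{\mathcal Z_\iota}$, and $|P_\tau f|\le2\iota\sup_z|P_\tau f_z|$ for $z\le2\iota$. Thus
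\[
\int\varpi|a||\nabla P_\tau f|^2\le Cm_\iota+C_\iota\tau^{1/2}.
\]
Pass to the limit along the sequence, then let $\tau\to0$, and then $\iota\to0$. Using \eqref{thin} once more to remove the factor $|a|$, we get
\[
\lim_{\tau\to0}\limsup\|\nabla P_\tau W\|_{\mathcal W_4}=0 .
\]

For fixed $\tau$, the function $\p_zA_\tau W$ is locally bounded in $H^1(dt\,dz)$. By \eqref{weak} it tends to zero strongly on bounded sets. So does $\delta_*\p_tA_\tau W$. The weights in \eqref{bounds} make the region of large $z$ negligible, so $\|\nabla W\|\to0$. Hardy's inequality gives $\|W/\z\|\to0$.
\end{proof}

From now on write $\fj=\cA f$ and $\fc=\cA\chi$. In the quadratic forms below, products of gradients are taken in the metric $\fg$.

\begin{lemma}[Wall vorticity]\label{lem-wall}
The trace $\omega_*(\cdot,0)$ is bounded in $L^2(-4,4)$.
\end{lemma}

\begin{proof}
We work in $z<z_0$, where $z_0$ is so small that $|U|$ is small and $-a$ is bounded below. Let $\fr$ denote any function such that $\fr$ and $\nabla\fr$ are bounded in $L^2$. Its trace on the wall is then bounded. We have
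\[
Q=a\fj+U\fc+\fr,\qquad \omega_*=\mu H(\fc+U\fj)+\fr,\qquad \chi_t=-\kappa\mu H\fj+\fr .
\]
In particular, $\fj$ has bounded trace. In this proof $\varpi(t,z)$ is a cutoff supported in $\{|t|<5,\ z<z_0\}$, equal to $1$ for $|t|\le4$ and $z$ near $0$. Put $X=\|z\varpi\nabla(\fc,\fj)\|$.

Expand the identity $\int\p_t(z^2\varpi^2Q\fc)=0$. Use \eqref{n1} for $Q_t$, and use $\fc_t=\cA\chi_t+O(1)$ in $L^2$. Integration by parts gives
\[
\int z^2\varpi^2\mu H\big(\nu|\nabla\fc|^2+(\nu-\kappa)U\nabla\fc\cdot\nabla\fj-\kappa a|\nabla\fj|^2\big)\le C(1+X).
\]
The quadratic form is positive definite, so $X\le C$.

Now test \eqref{n1} with $\Xi=\varpi^2\chi_z$, which vanishes on the wall. The right side is $O(1)$. Moving $\p_t$ onto $\Xi$, we find
\[
\int Q_t\,\Xi=\kappa\int\varpi^2\mu H(a\fj+U\fc+\fr)\,\fj_z+O(1)=O(1).
\]
Here the first and third terms are integrated by parts in $z$. The second is at most $CX$, since $|U|\le Cz$.

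On the wall, $\fg_{22}\chi_{zz}=\fc$. Hence
\[
\int\Xi\,\cA\omega_*=\int_{z=0}\varpi^2\omega_*\fc+\int\varpi^2\omega_*\fc_z+O(1).
\]
Insert the formula for $\omega_*$, and integrate by parts in the terms $\fc\,\fc_z$ and $\fr\,\fc_z$. The term $U\fj\,\fc_z$ is again at most $CX$. We conclude that
\[
\frac12\int_{z=0}\varpi^2\mu H\fc^2\le C+C\|\varpi\fc(\cdot,0)\|_{L^2}.
\]
This bounds the trace of $\fc$, and therefore that of $\omega_*$.
\end{proof}

\begin{lemma}[Positivity estimate]\label{lem-pos}
We have $\|\nabla^2W\|\to0$ on $\mathcal W_2$.
\end{lemma}

\begin{proof}
Take $\varpi$ supported in $\mathcal W_4$ and equal to $1$ on $\mathcal W_3$. Put
\[
\beta=\frac{\nu+\kappa}{\kappa(U+H)},\qquad \Xi=\varpi(f+\beta\chi).
\]
By Lemma \ref{lem-first}, the following hold in $L^2$:
\[
\nabla\Xi=o(1),\qquad \Xi/\z=o(1),\qquad \cA\Xi=\varpi(\fj+\beta\fc)+o(1),
\]
\[
\omega_*=\mu H(\fc+U\fj)+o(1),\qquad \chi_t=-\kappa\mu H\fj+o(1).
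\]
Testing \eqref{n1} with $-\Xi$ gives
\begin{equation}\label{pos}
\int\mathbf q_t\cdot\nabla\Xi+\nu\int\omega_*\cA\Xi+\nu\int_{z=0}\varpi\,\omega_*\fg_{22}f_z=o(1).
\end{equation}
The trace of $f_z$ tends to zero, by interpolation between Lemma \ref{lem-first} and \eqref{bounds}. So the wall term is $o(1)$ by Lemma \ref{lem-wall}.

We split the first integral into three parts. The first is
\[
\int\p_t(a\fg\nabla f)\cdot\nabla(\varpi f)=o(1).
\]
Its leading term is a total $t$-derivative, whatever the sign of $a$. In the term containing $f\nabla\varpi$ we move $\p_t$, and use $\nabla\varpi=O(\delta_*)$ and $\|\delta_*f_t\|\to0$.

In the other two parts we let $\p_t$ act on $\chi$, which vanishes on the wall. Then we integrate by parts in space:
\begin{align*}
\int\p_t(a\fg\nabla f)\cdot\nabla(\varpi\beta\chi)&=\int\varpi\beta a\,\chi_t\,\fj+o(1)=-\kappa\int\varpi\mu H\beta a\,\fj^2+o(1),\\
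\int\p_t\big[\fg(U\nabla\chi-\chi\nabla U)\big]\cdot\nabla\Xi&=-\int U\chi_t\,\cA\Xi+o(1)=\kappa\int\varpi\mu HU\,\fj(\fj+\beta\fc)+o(1).
\end{align*}
Thus \eqref{pos} becomes
\[
\int\varpi\mu H\Big(\big[(\nu+\kappa)U-\kappa\beta a\big]\fj^2+\big[\nu+(\nu+\kappa)\beta U\big]\fj\fc+\nu\beta\,\fc^2\Big)=o(1).
\]

By the choice of $\beta$, the first bracket equals $(\nu+\kappa)H$. Call the second bracket $\beta_1$. Its contribution is negligible, because
\[
\kappa\int\varpi\mu H\beta_1\fj\fc=-\int\varpi\beta_1\chi_t\,\cA\chi+o(1)=\int\varpi\beta_1\nabla\chi_t\cdot\nabla\chi+o(1)=o(1).
\]
Hence $\fj$ and $\fc$ tend to zero on $\mathcal W_3$. The $H^2$ estimate for the Dirichlet problem and Lemma \ref{lem-first} finish the proof.
\end{proof}

Lemmas \ref{lem-first} and \ref{lem-pos} contradict \eqref{lower}. This proves Proposition \ref{prop-lin}.

\subsection{Completion of the proof}
We return to the coordinates $(t,\theta)$. Let $\mathcal Y$ be the space of data $(g_1,g_2)\in L^2_{\rm loc}\times H^1_{\rm loc}$ such that $e^{Nt}(g_1,g_2)$ is periodic and $g_2=0$ on $\theta=\pi/2$. We give it the norm that defines $\mathfrak D$.

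The operator $\cL=(\cL_1,\cL_2)$ maps $\mathcal X$ to $\mathcal Y$, since $\Phi$ and $\Psi$ vanish on $\theta=\pi/2$. After conjugation by $e^{Nt}$, it acts on a compact cylinder. Up to compact terms it is triangular, and its diagonal entries are nonvanishing multiples of $\Delta^2$ and $\Delta$. These entries are invertible under our boundary conditions. So $\cL$ is Fredholm of index zero. By Proposition \ref{prop-lin} and Lemma \ref{lem-pot} it is injective, and hence bijective.

In the region $y\le2R_1$, rescale $(t,\theta)$ by $\delta$ and apply the elliptic estimates \cite{ADN}, first to $\cL_2$ and then to $\cL_1$. The transport terms cost one factor $\delta^{-1}$. Note also that $\psi-b\phi=-b\chi+\ell\psi$. Together with Lemma \ref{lem-far}, this gives
\begin{equation}\label{inv}
\nn{\y^M(w,\delta^2\nabla w)}+\sum_{i\le2}\nn{\y^M\delta^i\nabla^i(\psi-b\phi)}\le C\|\cL(\phi,\psi)\|_{\mathcal Y}.
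\end{equation}
By Lemma \ref{lem-pot} and elliptic regularity, $(\phi,\psi)$ is then bounded in $H^3$ on unit intervals of $t$, with the loss of a fixed power of $\delta$.

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
We may assume $\sigma<\frac14$. Below, $K$ denotes absolute constants, and we fix $N$ much larger than all of them. Let $(\Phi,\Psi)$ be given by Proposition \ref{prop-app} with $n=N+1$.

For $T>t_0+2$, choose a periodic function $\delta$ as in Section 3.1, with $\delta=e^{-t}$ on $[t_0,T+1]$ and $\sup\delta\le e^{1-t_0}$. This is possible by taking $\lambda=-\frac1{32}$ on a long interval after $T+2$. On $[t_0,T+1]$ the approximate solution has the form \eqref{bg}. Multiply its functions $e_i$ by a cutoff in $t$ that is supported in this interval and equals $1$ on $[t_0+\frac12,T]$. This preserves the wall conditions and defines a background. Its size is at most $\rho_1$ if $\dist_k$ is small, $k$ is large and $t_0$ is large, independently of $T$.

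Where the cutoff equals $1$,
\[
\cN(\Phi+\phi,\Psi+\psi)=\cN(\Phi,\Psi)+\cL(\phi,\psi)+\mathcal Q(\phi,\psi),
\]
with
\[
\mathcal Q=\Big(r^{2\gamma-2}\big(\{\phi,\omega\}-\{\psi,j\}\big),\ \ r^{-2}\{\phi,\psi-b\phi\}\Big).
\]
Each term of $\mathcal Q$ has a factor that carries the weight $\y^M$ in \eqref{inv}. Also, $\mathcal Q_2=0$ on $\theta=\pi/2$.

Let $\vartheta_T(t)$ be a cutoff supported in $(t_0+\frac12,T)$ and equal to $1$ on $[t_0+1,T-1]$. By \eqref{inv} and the Sobolev embeddings,
\[
\big\|\vartheta_T\big(\mathcal Q(\cL^{-1}g)-\mathcal Q(\cL^{-1}g')\big)\big\|_{\mathcal Y}\le Ce^{(K-N)t_0}\big(\|g\|_{\mathcal Y}+\|g'\|_{\mathcal Y}\big)\|g-g'\|_{\mathcal Y}.
\]
Proposition \ref{prop-app} gives $\|\vartheta_T\cN(\Phi,\Psi)\|_{\mathcal Y}\le Ce^{-t_0}$. So, for large $t_0$, the map
\[
g\mapsto-\vartheta_T\big(\cN(\Phi,\Psi)+\mathcal Q(\cL^{-1}g)\big)
\]
is a contraction of the unit ball of $\mathcal Y$. Its fixed point gives a solution of \eqref{sys}--\eqref{bc} on $t_0+1<t<T-1$.

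All bounds are independent of $T$. Along a subsequence $T\to\infty$, we therefore obtain a solution on $t>t_0+1$. It extends by odd reflection across $\theta=\pi/2$, and it is smooth by elliptic regularity. The elliptic estimates at scale $1/r$ show that the remainder and its first two derivatives are $O(r^{K-N})$ for $r>3R$.

The estimate \eqref{est2} now follows from Proposition \ref{prop-app}(i) and the definition of $(\Phi^0,\Psi^0)$. For the profile, we have $\eta=y+O(r^{-2}y^3)$ and $\xi=r+O(r^{-1}y^2)$. Hence $(\Phi^0,\Psi^0)-\xi(F,G)(\eta)$ has order $-1$. Since $\nabla_{\xi,\eta}$ is $r^{-1}\nabla$ up to a rotation, \eqref{est1} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{th1} to the profile of Proposition \ref{prop-GC}, and reflect the solution. Here $r^2=2|Z|/\eps$ and $|d\zeta/dZ|=1/(\eps r)$. So the components of $\mathbf u$ along the coordinate lines are $r^{-1}(\phi_\eta,-\phi_\xi)$, and similarly for $\mathbf h$.

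The term $\xi\eta$ gives the uniform stream, and $-d\xi$ contributes $O(1/r)$. The rapidly decaying part contributes $(F'(\eta)-1,0)+O(1/r)$. Finally, $\p_Yu_1=\phi_{\eta\eta}/(\eps r^2)$ on the plate. Both estimates now follow from \eqref{est1}.
\end{proof}

\appendix
\section{Leading order similarity profiles}\label{apA}
The profiles for the plate are classical \cite{GC,Gl,SW}. We include a short existence proof for completeness.

\begin{proposition}\label{prop-GC}
Let $\gamma=1$. There is an admissible profile for every sufficiently small $b>0$. If $\nu=\kappa$, there is one for every $b\in(0,1)$.
\end{proposition}

\begin{proof}
Solve \eqref{ode} with $F(0)=F'(0)=G(0)=0$, $F''(0)=1$ and $G'(0)=c\ge0$. The function $I=F'G-FG'=\kappa G''$ satisfies
\[
\nu F'''=-FF''+GI/\kappa,\qquad I'=GF''-FI/\kappa .
\]
This system for $(F'',I)$ is cooperative while $G\ge0$. Hence $F''>0$, $I\ge0$ and $G'\ge c$, and $G/F$ is nonincreasing. Adding the two equations,
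\[
(\nu F''+I)'=-(F-G)(F''+I/\kappa).
\]

Suppose that $F>G$ at some point $y_0$. Then $F-G$ is bounded below by a positive multiple of $y$ beyond $y_0$. So the solution is global, and $F''$, $G''$ have Gaussian decay. The ratio
\[
b(c)=G'(\infty)/F'(\infty)\le G(y_0)/F(y_0)
\]
is less than $1$. The set of such $c$ is open and contains $0$, and $b(c)$ is continuous on it. We have $b(0)=0$, and $b(c)>0$ for $c>0$. The scaling $(F,G)\mapsto s(F,G)(sy)$ normalizes $F'(\infty)=1$. This proves the first claim.

If $\nu=\kappa$, the functions $F_\pm=F\pm G$ satisfy $\nu F_\pm'''=-F_\mp F_\pm''$. Then $0<F_-''\le1$ and $F_-\ge-cy$, so the solution is global for all $c$. The limit
\[
F_-'(\infty)=-c+\int_0^\infty F_-''\,dy
\]
is continuous in $c$ and positive at $c=0$. It is negative for large $c$, because $F_-''\le e^{-cy^2/(2\nu)}$. As $c$ increases to the first zero of this limit, $F_-'(\infty)\to0$ while $F_+'(\infty)\ge c$. Hence $b(c)\to1$.
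\end{proof}

\section{Solvability and estimates for the linearized layer system}\label{apB}
We prove Proposition \ref{prop-layer}. Pairings use the weight $\y^{2M}$, and $V_M'$ is the corresponding dual space. The condition on $\p_yv_2$ is the natural boundary condition, so its right side is part of the data in $V_M'$.

\subsection{Two basic estimates}
As $y\to\infty$, the matrix $\sA$ tends rapidly to a constant positive definite matrix, because $b<1$. After integration by parts, the term $-y\sA\p_y$ contributes $(M+\frac12)\sA$ for large $y$. Replacing $\p_t$ by $\p_t+\alpha$ contributes $(\operatorname{Re}\alpha)\sA$.

So if $|\operatorname{Re}\alpha|\le M-C_0$, the operator $L_\alpha=e^{-\alpha t}Le^{\alpha t}$ satisfies, for some $R_3$,
\begin{equation}\label{gard}
\operatorname{Re}\int\langle L_\alpha v,v\rangle\,dt\ge c\|v\|^2_{L^2V_M}-C\|v\|^2_{L^2(y<R_3)} .
\end{equation}
The drift is unbounded, so we justify \eqref{gard} by inserting cutoffs in $y/n$ and letting $n\to\infty$.

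The zeros of $F'^2-G'^2$ have finite order. So if $\dist_k$ is small and $k$ is large, the measure of $\{y:|\det\sA(t,y)|\le\iota\}$ tends to zero with $\iota$, uniformly in $t$. On this set we use $H^1\subset L^\infty$. Off it, we use $\|\sA u\|_{L^2}^2\le C\|\sA u\|_{H^{-1}}\|\sA u\|_{H^1}$. For every $\iota>0$ and every bounded interval $(0,R')$, this gives
\begin{equation}\label{interp}
\|u\|_{L^2(0,R')}\le\iota\|u\|_{H^1(0,R')}+C_{\iota,R'}\|\sA u\|_{H^{-1}(0,R')} .
\end{equation}

\subsection{The operator at the profile}
Let $L^0$ be the operator at the profile, and let $T(\alpha)$ be obtained from it by replacing $\p_t$ with $\alpha\in\mathbb C$. We let $T(\alpha)$ act from $\{v\in V_M:\ yv_y\in V_M'\}$ to $V_M'$. By the stationary form of \eqref{gard} and Lions' version of the Lax--Milgram lemma, $T(\alpha)+C1_{y<R_3}$ is invertible. So $T(\alpha)$ is an analytic family of Fredholm operators of index zero.

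Let $\tau=\operatorname{Im}\alpha$ and $\mu\ge0$, and suppose that $(T(\alpha)+\mu\tau^2)v=g$. Put
\[
X=\|v\|_{V_M}+\sqrt\mu\,|\tau|\,\|\y^Mv\|_{L^2}.
\]
The energy inequality and the equation give, respectively,
\[
X\le C\big(\|g\|+\|v\|_{L^2(0,R_3)}\big),\qquad \|\sA v\|_{H^{-1}(0,R_3)}\le C\big(|\tau|^{-1}+\sqrt\mu\big)\big(X+\|g\|\big).
\]
By \eqref{interp}, $X\le C\|g\|$ when $|\tau|$ is large and $\mu$ is small.

The analytic Fredholm theorem now shows that $T(\alpha)$ is invertible in the strip $|\operatorname{Re}\alpha|\le M-C_0$, except at finitely many points. Let $\Sigma_M$ be the set of their real parts. For real $\alpha\notin\Sigma_M$, the inverse of $T(\alpha+i\tau)+\mu\tau^2$ is bounded uniformly in $\tau\in\R$ and in small $\mu\ge0$.

To prove (i), mollify $e^{-\alpha t}v$ in $t$. The result is a bounded smooth function with values in the domain of $T$. Its Fourier transform is a distribution annihilated by $T(\alpha+i\tau)$. This family has a smooth inverse, so $v=0$.

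\subsection{Nearby layers}
We prove (ii). After conjugation by $e^{\alpha t}$, the data $g$ lie in $H^l(\R;V_{M'}')$ for all $l$ and $M'$. Consider the regularized problem
\[
(L_\alpha-\mu\p_t^2)v=g .
\]
Let $\|g\|_l$ be the norm of $H^l(\R;V_M')$, and put
\[
X_l=\|v\|_{H^lV_M}+\sqrt\mu\,\|\y^Mv_t\|_{H^lL^2}.
\]

Differentiate the equation $l\ge1$ times in $t$. The derivatives of $\sA$ decay rapidly in $y$, so \eqref{gard} gives, for some $R'$,
\[
X_l\le C\big(\|g\|_l+X_{l-1}+\|\p_t^lv\|_{L^2(y<R')}\big).
\]
The equation differentiated $l-1$ times gives
\[
\|\sA\p_t^lv\|_{L^2H^{-1}(0,R')}\le C\big(\|g\|_{l-1}+X_{l-1}+\sqrt\mu\,X_l\big).
\]
By \eqref{interp} and induction on $l$, for $\mu$ small depending on $l$,
\begin{equation}\label{Xl}
X_l\le C_l\big(\|g\|_l+\|v\|_{L^2(y<R_3)}\big).
\end{equation}
The constant $C_1$ is uniform over all layers with small $\dist_k$.

By Plancherel's theorem and the uniform bound on $T(\alpha+i\tau)^{-1}$,
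\[
\|v\|_{L^2V_M}\le C\|L^0_\alpha v\|_0\le C\|g\|_0+C(\dist_k+\sqrt\mu)X_1 .
\]
So $X_1\le C\|g\|_1$ if $\dist_k$ and $\mu$ are small. The same estimate holds for all operators on the segment from $L^0$ to $L$.

For $\mu>0$, the operator $L^0_\alpha-\mu\p_t^2$ is invertible by the Fourier transform, and $L-L^0$ is a bounded perturbation of it. The method of continuity therefore gives a solution $v$. For fixed $\mu$, difference quotients in $t$ and truncated weights in $y$ show that $v\in H^lV_{M'}$ for all $l$ and $M'$.

The estimate \eqref{Xl} holds for every $M'\ge M$, and its right side is already bounded. So we can let $\mu\to0$. The equation then bounds all $y$-derivatives of $v$. Undoing the conjugation, we obtain a solution of order $\alpha$. \qed

\end{document}
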